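# A Gidas–Ni–Nirenberg theorem for the complex Monge–Ampère equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solution of $(dd^cu)^n=f(u)\,dV$ with zero boundary values on the ball of $\mathbb C^n$ is radial, for every continuous positive $f$. More generally, solutions inherit the rotational symmetry of any bounded balanced, quasi-balanced or complete Hartogs domain. No smoothness of the domain or the solution is assumed. We also prove uniqueness for the Kähler–Einstein mean field equation on all bounded quasi-balanced domains, and a Pólya–Szegő inequality on the ball without a symmetry assumption.

## 1. Introduction

Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $dV=(dd^c|z|^2)^n$. Write $|A|=\int_A dV$, so that the unit ball $B$ has volume 1. On a bounded pseudoconvex domain $\Omega\subset\mathbb C^n$, consider
$$(dd^cu)^n=f(z,u)\,dV\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1}$$
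A *solution* is a plurisubharmonic (psh) function $u\in C(\overline\Omega)$ satisfying (1) in the sense of Bedford–Taylor. The most studied case is the mean field equation
$$(dd^cu)^n=\Lambda\,\frac{e^{-u}dV}{\int_\Omega e^{-u}dV},\qquad u|_{\partial\Omega}=0,\qquad \Lambda>0, \tag{2}$$
whose smooth solutions are potentials of Kähler–Einstein metrics with positive Ricci curvature.

For $n=1$, radial symmetry on the disc is the theorem of Gidas, Ni and Nirenberg [GNN]. For $n\ge2$, real reflections do not preserve the equation, so moving planes do not apply (see [Li], [DWWZ]). We settle the resulting symmetry problem for (1).

### Previous results

- Berman and Berndtsson [BB1] solved (2) for $\Lambda<(n+1)^n$ on hyperconvex domains. They conjectured that solutions on $B$ are radial. C. Li [Li] excluded smooth solutions on $B$ for $\Lambda\ge(n+1)^n$.
- On smooth strongly pseudoconvex circled domains, Guedj, Kolev and Yeganefar [GKY] proved uniqueness among circle-invariant solutions, provided the domain is strictly convex for the metric of one of them.
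- Uniqueness, and hence symmetry, is known for (2) with small $\Lambda$ (Lu–Phung [LP]). It is known for (1) under an eigenvalue bound on the slope of $f^{1/n}$ (Badiane–Zeriahi [BZ]).
- In November 2026, Chen–Ma [CM] and Deng–Wang–Wang–Zhou [DWWZ] proved the Berman–Berndtsson conjecture and the sharp Moser–Trudinger inequality. Their proofs use the Kähler–Einstein Bochner identity and the geometry of the sphere. They treat $f=ce^{-u}$ on the ball.

To my knowledge, for $n\geq 2$ no symmetry theorem was known for other nonlinearities or other domains, except as a consequence of uniqueness.

### New results

Fix $m\in\mathbb Z_{\ge0}^n\setminus\{0\}$. Put $|m|=\sum m_j$ and
$$\lambda\cdot z=(\lambda^{m_1}z_1,\dots,\lambda^{m_n}z_n),\qquad 0^0=1 .$$
A set $W$ is *$m$-balanced* if $\lambda\cdot W\subset W$ for all $|\lambda|\le1$. The choice $m=(1,\dots,1)$ gives balanced domains, positive weights give quasi-balanced domains, and $m=(1,0,\dots,0)$ gives complete Hartogs domains. *Invariant* will mean invariant under $z\mapsto e^{i\theta}\cdot z$.

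**Theorem A.** *Let $\Omega$ be a bounded $m$-balanced pseudoconvex domain. Let $f$ be continuous on $\overline\Omega\times(-\infty,0]$ and positive on $\Omega\times(-\infty,0)$. Assume:*

*(H) For all $t<0<c$, the set $W_{t,c}=\{z\in\Omega:f(z,t)>c\}$ is $m$-balanced and pseudoconvex, or empty.*

*Then every solution of (1) is invariant.*

Condition (H) is automatic if $f=f(u)$, or if $f=f(|z|,u)$ is nonincreasing in $|z|$.

**Corollary.** *Let $f$ be continuous and positive as in Theorem A.*

1. *If $\Omega=B$ and $f=f(|z|,u)$ is nonincreasing in $|z|$, every solution is radial.*
2. *If $\Omega$ is balanced and $f=f(u)$, every solution is invariant under the identity component of the group of linear automorphisms of $\Omega$.*

**Theorem B.** *On a bounded quasi-balanced pseudoconvex domain, (2) has at most one solution for each $\Lambda>0$. On a bounded balanced hyperconvex domain, it has exactly one solution if $\Lambda<(n+1)^n$ and none otherwise.*

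The existence assertion in Theorem B is that of [BB1]. For the last result, write $I(u)=\int(-u)(dd^cu)^n$, and let $\operatorname{Cap}$ be the Bedford–Taylor capacity relative to $B$.

**Theorem C.** *Let $u\in C(\overline B)$ be psh, with zero boundary values and finite Monge–Ampère mass. There is a radial psh function $u^\sharp$ with zero boundary values such that*
$$I(u^\sharp)\le I(u),\qquad |\{u^\sharp\le t\}|\ge|\{u\le t\}|\quad\text{for all }t<0 .$$
*Consequently every compact $K\subset B$ satisfies*
$$|K|\le\exp\big(-n\operatorname{Cap}(K)^{-1/n}\big),\tag{3}$$
*with equality for balls centred at $0$.*

The first assertion was known for circle-invariant $u$ [BB2]. It reduces the best constant in each Sobolev inequality $\|u\|_{L^p(B)}^{n+1}\le C\,I(u)$ to the radial case. In [DWWZ], (3) is proved with the extra factor $\exp(1+\frac12+\dots+\frac1n)$.

### Method

Our method shares some features with the work of He, Li and Xu [HLX] on residual Monge–Ampère masses. They split $u$ into its circular mean
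$$u_{\rm sym}(z)=\frac1{2\pi}\int_0^{2\pi}u(e^{i\theta}\cdot z)\,d\theta$$
and an alternating part. A Pohozaev identity on the discs bounded by the circle orbits then trades angular derivatives for the radial derivative, which they assume bounded.

We too use the circular mean and the radial derivative. We extend the circle of rotates of $u$ to a disc of psh functions (§3). Moving into the disc enlarges the sublevel sets, at a definite rate unless $u=u_{\rm sym}$ (§4). A Pohozaev-type comparison with the dilates of $u$ shows that this rate is zero for a solution (§6). The bound on the radial derivative that this requires always holds in $L^1$ (§5).

The overall scheme is indebted to the symmetry proofs of Lions [Lio] and Brock [Br]. The use of dual norms in §4 follows Berndtsson–Lempert [BL]. Lemma 6 adapts an argument of Berndtsson [B2].

## 2. Tools

Let $\mathcal P$ be the class of psh functions $v\in C(\overline\Omega)$ with $v|_{\partial\Omega}=0$ and $\int_\Omega(dd^cv)^n<\infty$. A nonzero element of $\mathcal P$ is negative in $\Omega$. Put $E=-I/(n+1)$, and let $\mathbb D$ be the unit disc. We use three known results.

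**Energy** [Ce]. If $v\in\mathcal P$, and $w\in C(\overline\Omega)$ is psh with $v\le w\le0$, then $w\in\mathcal P$. For $v,w\in\mathcal P$,
$$E(w)-E(v)=\frac1{n+1}\sum_{j=0}^n\int(w-v)(dd^cw)^j\wedge(dd^cv)^{n-j}\le\int(w-v)(dd^cv)^n.\tag{4}$$

**Envelopes** [W], [BT]. Let $b$ be continuous on the boundary of a bounded domain. Its *envelope* is the supremum of the psh functions whose upper limits at the boundary are at most $b$. If the envelope tends to $b$ at every boundary point, then it is continuous and psh, and it solves the homogeneous Monge–Ampère equation. Changing $b$ by at most $\eta$ changes the envelope by at most $\eta$.

**Berndtsson's positivity theorem** [B1, Theorem 1.1]. Let $W$ be a bounded $m$-balanced pseudoconvex domain, with Bergman space $A^2(W)$. Let $\varphi$ be bounded, continuous and psh on $\mathbb D\times W$, and let $\mu$ be a complex measure with compact support in $W$. Then
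$$\tau\longmapsto\log\sup_{0\ne h\in A^2(W)}\frac{\left|\int h(\tau\cdot z)\,d\mu(z)\right|^2}{\int_W|h|^2e^{-\varphi(\tau,\cdot)}dV}\tag{5}$$
is subharmonic or identically $-\infty$.

Indeed, (5) is the logarithm of the squared norm of a holomorphic section of the dual of the Bergman bundle. The theorem is stated in [B1] for smooth data. For the form above, exhaust $W$ and approximate $\varphi$ from above by smooth strictly psh functions. By Montel's theorem and Fatou's lemma, the corresponding functions decrease to (5).

The next two lemmas let us avoid boundary terms.

**Lemma 1.** *Let $u,\rho\in\mathcal P$ with $\rho\not\equiv0$, and let $\eta>0$. For all large $M$, and then all small $\eta'>0$, the function $u'=\max(u-\eta',M\rho)\in\mathcal P$ satisfies*
$$\|u'-u\|_\infty\le\eta,\qquad E(u')\ge E(u)-\eta,$$
*and equals $M\rho$ outside the compact set $\{M\rho\le-\eta'\}$.*

*Proof.* For large $M$ we have $M\rho\le u+\eta$. This gives the first assertion when $\eta'\le\eta$. The last assertion is clear, and by Stokes' theorem it shows that $u'$ has the same total mass as $M\rho$. By (4),
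$$E(u)-E(u')\le\int(u-u')(dd^cu')^n\le\eta'M^n\int(dd^c\rho)^n.\qquad\square$$

**Lemma 2.** *Let $\Sigma\subset\mathbb C$ be a disc or an annulus. Let $U\in C(\overline\Sigma\times\overline\Omega)$ be psh with $(dd^cU)^{n+1}=0$. Suppose that $U(\tau,z)=v(z)$ for all $\tau$ and all $z$ outside a compact subset of $\Omega$, where $v\in\mathcal P$. Then $U_\tau=U(\tau,\cdot)\in\mathcal P$, and $E(U_\tau)$ is continuous on $\overline\Sigma$ and harmonic in $\Sigma$.*

*Proof.* Every $U_\tau$ has the same mass as $v$, so continuity follows from (4). Put $S=\sum_{j=0}^n(dd^cU)^j\wedge(dd^cv)^{n-j}$ on $\Sigma\times\Omega$. For a test function $\chi(\tau)$, formula (4) and integration by parts give
$$(n+1)\int_\Sigma\big(E(U_\tau)-E(v)\big)dd^c\chi=\int(U-v)\,S\wedge dd^c\chi=\int\chi\,\big[(dd^cU)^{n+1}-(dd^cv)^{n+1}\big]=0 .$$
The first two equalities hold for smooth functions. They pass to our case by convolution, since $U-v$ has compact support in $z$. $\square$

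## 3. Filling in the circle of rotates

In §§3–5, $\Omega$ is $m$-balanced and $0\not\equiv u\in\mathcal P$. We extend $u$ by zero to $\mathbb C^n$. Define continuous data on $\partial(\mathbb D\times\Omega)$ by
$$b(\tau,z)=u(\tau^{-1}\cdot z)\ \text{ if }|\tau|=1,\qquad b(\tau,z)=0\ \text{ if }z\in\partial\Omega .$$
Let $\Phi$ be the envelope of $b$, and write $\Phi_\tau=\Phi(\tau,\cdot)$.

**Proposition 3.**

(a) *$\Phi$ is psh and continuous on $\overline{\mathbb D}\times\overline\Omega$, has boundary values $b$, and satisfies $(dd^c\Phi)^{n+1}=0$. In particular $\Phi_1=u$.*

(b) *$\Phi(\lambda\tau,\lambda\cdot z)\le\Phi(\tau,z)$ for $|\lambda|\le1$, with equality when $|\lambda|=1$.*

(c) *$\Phi_0\le u_{\rm sym}$.*

(d) *For every $\tau$, $\ \int(\Phi_\tau-u)(dd^cu)^n\ge0$ and $I(\Phi_\tau)\le I(u)$.*

*Proof.* (a), (c). By subharmonicity in $\tau$, $\Phi(\cdot,z)$ lies below the Poisson integral of $b(\cdot,z)$. This proves (c) and gives a continuous upper barrier with boundary values $b$.

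For a lower barrier, put $\rho(z)=\max_\theta u(e^{i\theta}\cdot z)$. This is an invariant element of $\mathcal P$, negative in $\Omega$. Given $\eta>0$, choose in turn:

- $M>0$ with $M\rho\le u+\eta$;
- $r_0\in(0,1)$ with $M\rho>-\eta$ on $\Omega\setminus r_0\cdot\Omega$, which is possible because this set lies within $O(1-r_0)$ of $\partial\Omega$;
- $A>0$ with $A\log r_0<\min M\rho$.

Set
$$\Psi(\tau,z)=\max\{u(\tau^{-1}\cdot z)-\eta+A\log|\tau|,\ M\rho(z)\}.$$
The first entry is psh where $|\tau|>r_0$ and $\tau^{-1}\cdot z\in\Omega$. Everywhere else it is strictly smaller than the second entry. So $\Psi$ is continuous and psh. On the boundary, $|\Psi-b|\le\eta$. Hence $\Phi\ge\Psi-\eta$, and the lower limits of $\Phi$ at the boundary are at least $b-2\eta$. As $\eta$ is arbitrary, (a) follows.

(b) The data $b$, and hence $\Phi$, are preserved by $(\tau,z)\mapsto(\lambda\tau,\lambda\cdot z)$ for $|\lambda|=1$. So $\lambda\mapsto\Phi(\lambda\tau,\lambda\cdot z)$ is radial and subharmonic, and therefore nondecreasing in $|\lambda|$.

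(d) Take $u'$ from Lemma 1 with the same $\rho$, and let $\Phi'$ be the envelope built from $u'$. Then $\|\Phi'-\Phi\|_\infty\le\eta$ and $\Phi'\ge M\rho$. The Poisson bound gives $\Phi'=M\rho$ for $z$ outside the invariant compact set $\{M\rho\le-\eta'\}$.

By Lemma 2, $E(\Phi'_\tau)$ is harmonic. It equals $E(u')$ on the unit circle, hence everywhere. By (4),
$$E(u)-\eta\le E(\Phi'_\tau)\le E(u)+\int(\Phi'_\tau-u)(dd^cu)^n .$$
Letting $\eta\to0$ gives the first inequality in (d). The second follows because the positive measures $(-\Phi'_\tau)(dd^c\Phi'_\tau)^n$ converge weakly to $(-\Phi_\tau)(dd^c\Phi_\tau)^n$. $\square$

## 4. Sublevel sets grow

**Proposition 4.**

(i) *If $W\subset\Omega$ is open, pseudoconvex and $m$-balanced, then*
$$|W\cap\{\Phi_r\le t\}|\ge|W\cap\{u\le t\}|\qquad(0\le r\le1,\ t<0).$$

(ii) *If $u$ is not invariant, then for a set of $t<0$ of positive measure,*
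$$\liminf_{\varepsilon\downarrow0}\frac{|\{\Phi_{e^{-\varepsilon}}\le t\}|-|\{u\le t\}|}{\varepsilon}>0.\tag{6}$$

*Proof.* (i) Each component of $W$ is $m$-balanced, so we may assume $W$ connected. Fix $t$ and put $K_r=W\cap\{\Phi_r\le t\}$. Let $q$ be a bounded measurable function with compact support in $W$ that vanishes outside $K_1$. For $k\in\mathbb N$ define
$$\ell_\tau(h)=\int h(\tau\cdot z)\,q(z)\,dV,\qquad N_k(\tau)=\sup_{0\ne h\in A^2(W)}\frac{|\ell_\tau(h)|^2}{\int_W|h|^2e^{-k(\Phi_\tau-t)_+}dV}.$$

The function $N_k$ is continuous on $\overline{\mathbb D}$, and $\log N_k$ is subharmonic by (5). It is radial: replace $h(z)$ by $h(\lambda\cdot z)$ with $|\lambda|=1$, and use Proposition 3(b). At $\tau=1$ the weight equals 1 on $K_1$, so Cauchy–Schwarz gives $N_k(1)\le\|q\|_{L^2}^2$. The maximum principle then gives $N_k(r)\le\|q\|_{L^2}^2$.

Let $k\to\infty$, and then take the supremum over $q$ with $\|q\|_{L^2}\le1$. We obtain
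$$\int_{K_1}|h(r\cdot z)|^2dV\le\int_{K_r}|h|^2dV\qquad\text{for all }h\in A^2(W).\tag{7}$$
The case $h=1$ is (i).

(ii) We first show that
$$|\{u_{\rm sym}<t\}|>|\{u\le t\}|\tag{8}$$
for a set of $t<0$ of positive measure. Both sides have integral $\int|u|\,dV$ over $t<0$. If (8) failed almost everywhere, the two sides would therefore agree almost everywhere. This would give
$$\int(u-u_{\rm sym})^2dV=\int u^2dV-\int u_{\rm sym}^2\,dV=0,$$
contrary to assumption.

It remains to show that (8) implies (6). Fix such a $t$, and take $W=\Omega$ and $q=1_{K_1}$. The set $K_1$ is compact. It has positive volume, because (8) forces $\{u<t\}\neq\emptyset$. Put
$$N(r)=\lim_{k\to\infty}N_k(r)=\sup_{0\neq h\in A^2(\Omega)}\frac{|\ell_r(h)|^2}{\int_{K_r}|h|^2dV}.$$
Then $\log N(r)$ is a convex nondecreasing function of $\log r\in(-\infty,0]$. By (7), and by testing with $h=1$,
$$|K_1|^2/|K_r|\le N(r)\le|K_1|=N(1).$$
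If $N$ is not constant on $(0,1]$, convexity gives $c>0$ with $N(e^{-\varepsilon})\le e^{-c\varepsilon}|K_1|$ for small $\varepsilon$. Then $|K_{e^{-\varepsilon}}|\ge e^{c\varepsilon}|K_1|$, which proves (6).

Suppose instead that $N\equiv|K_1|$. Choose $r_j\downarrow0$ and $h_j\in A^2(\Omega)$ with
$$\int_{K_{r_j}}|h_j|^2dV=|K_1|,\qquad \ell_{r_j}(h_j)\to|K_1|.$$
Expanding the square and using (7), we get
$$\int_{K_1}|h_j(r_j\cdot z)-1|^2dV\to0.\tag{9}$$

Every compact subset of $G=\{\Phi_0<t\}$ lies in $K_{r_j}$ for large $j$. So a subsequence of $h_j$ converges locally uniformly on $G$ to a holomorphic function $h$ with $\int_G|h|^2dV\le|K_1|$. If $u(z)<t$, then $0\cdot z\in G$ by Proposition 3(b). Thus (9) and continuity give $h(0\cdot z)=1$ on $\{u<t\}$.

Now let $u_{\rm sym}(z)<t$. Some rotate of $z$ lies in $\{u<t\}$, so again $h(0\cdot z)=1$. By Proposition 3(b) and (c), the disc $\{\lambda\cdot z:|\lambda|\le1\}$ lies in $G$. Hence the mean of $|h|^2$ over the orbit of $z$ is at least 1. Integrating over the invariant set $\{u_{\rm sym}<t\}$ gives
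$$|\{u_{\rm sym}<t\}|\le\int_G|h|^2dV\le|K_1|.$$
This contradicts (8). $\square$

## 5. An $L^1$ bound on the radial derivative

The next lemma is an $L^1$ analogue of the directional Lipschitz hypothesis of [HLX]. It is immediate when $u$ is Lipschitz.

**Lemma 5.** *As $\varepsilon\downarrow0$, $\ \int_\Omega|u(e^\varepsilon\cdot z)-u(z)|\,dV=O(\varepsilon)$.*

*Proof.* Constants may depend on $u$, $\Omega$ and $m$. The sets $\Omega_d=e^{-d}\cdot\Omega$ decrease as $d\geq0$ increases, and
$$|\Omega\setminus\Omega_d|=(1-e^{-2|m|d})|\Omega|\le Cd .$$

*Step 1: the boundary layer.* If $\Omega\subset\{|z|<R\}$, Błocki's inequality [Bl] gives
$$\int(-u)^n\,dd^cu\wedge(dd^c|z|^2)^{n-1}\le n!\,R^{2n-2}I(u).$$
So $\int(-u)^n\Delta u<\infty$. Bounded psh functions lie in $W^{1,2}_{\rm loc}$. Testing $\Delta u$ against $(-u-\eta)_+^n$ and letting $\eta\to0$, we get $\int(-u)^{n-1}|\nabla u|^2dV<\infty$. The same truncations show that $g=(-u)^{(n+1)/2}$ belongs to $W^{1,2}(\mathbb C^n)$.

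Since $g$ has compact support, $\int|g(e^d\cdot z)-g(z)|^2dV\le Cd^2$ for $0<d\le9$. On $\Omega\setminus\Omega_d$ we have $g(e^d\cdot z)=0$, so $\int_{\Omega\setminus\Omega_d}|u|^{n+1}dV\le Cd^2$. By Hölder's inequality,
$$\int_{\Omega\setminus\Omega_d}|u|\,dV\le Cd^{\,1+1/(n+1)}\qquad(0<d\le9).\tag{10}$$

*Step 2: an estimate on each orbit.* By the Riesz decomposition, a subharmonic function $v$ on $\{|\zeta|<2\}$ satisfies $\int_{|\zeta|<3/2}|\nabla v|\le C\int_{|\zeta|<2}|v|$. After scaling, a subharmonic $v$ on $\{|\zeta|<2d\}$ satisfies
$$\int_{|\zeta|<d}|v(\zeta+\varepsilon)-v(\zeta)|\le\frac{C\varepsilon}{d}\int_{|\zeta|<2d}|v|\qquad(0<2\varepsilon<d).$$

Let $2\varepsilon<d\le1$. Apply this to $v(\zeta)=u(e^\zeta\cdot z)$, and integrate over $z\in A_d=\Omega_{2d}\setminus\Omega_{7d}$. We have
$$e^\zeta\cdot A_d\supset\Omega_{3d}\setminus\Omega_{6d}\ \ (|\zeta|<d),\qquad e^\zeta\cdot A_d\subset\Omega\setminus\Omega_{9d}\ \ (|\zeta|<2d).$$
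The Jacobians of these maps are bounded above and below. With (10), this gives
$$\int_{\Omega_{3d}\setminus\Omega_{6d}}|u(e^\varepsilon\cdot z)-u(z)|\,dV\le\frac{C\varepsilon}d\int_{\Omega\setminus\Omega_{9d}}|u|\,dV\le C\varepsilon\,d^{1/(n+1)} .$$
Taking $d=1$ and integrating over $z\in\Omega_2$ instead bounds the integral over $\Omega_3$ by $C\varepsilon$.

Now sum over the dyadic $d\in(2\varepsilon,1]$. The part of $\Omega$ not covered lies in $\Omega\setminus\Omega_{12\varepsilon}$. This set has volume $O(\varepsilon)$, and $u$ is bounded. $\square$

## 6. Proof of Theorem A

Let $u$ be a solution that is not invariant. Since $f(z,u)$ is bounded, $u\in\mathcal P$. For a continuous function $g(z,t)$ and a bounded function $v\le0$, put
$$J_g(v)=\int_\Omega\int_{v(z)}^0g(z,t)\,dt\,dV .$$
Let $r=e^{-\varepsilon}$ and $w(z)=u(e^\varepsilon\cdot z)$. Then $\Phi_r\le w$. On $r\cdot\Omega$ this is Proposition 3(b), and elsewhere $w=0$. Both $\Phi_r$ and $w$ tend uniformly to $u$ as $\varepsilon\to0$.

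Fix $\delta>0$ and split $f=f_1+f_2$, where $f_1=(f-\delta)_+$ and $f_2=\min(f,\delta)$. We estimate
$$D_\delta(\varepsilon)=J_{f_1}(\Phi_r)-J_{f_1}(u)$$
from above and below.

*Upper bound.* Lemma 5 and the uniform continuity of $f$ on compact sets give the Pohozaev-type relation
$$\int(w-u)f(z,u)\,dV=J_f(u)-J_f(w)+o(\varepsilon).\tag{11}$$
For small $\varepsilon$, we have $f_1(z,t)\le f(z,u(z))$ whenever $\Phi_r(z)\le t\le w(z)$. Proposition 3(d) and equation (1) give $\int(\Phi_r-u)f(z,u)\,dV\ge0$. Therefore
$$J_{f_1}(\Phi_r)-J_{f_1}(w)\le\int(w-\Phi_r)f(z,u)\,dV\le\int(w-u)f(z,u)\,dV .$$
Together with (11), this yields
$$D_\delta(\varepsilon)\le J_{f_2}(u)-J_{f_2}(w)+o(\varepsilon).$$
By (H), $f_2(r\cdot z,t)\ge f_2(z,t)$. A change of variables then gives $J_{f_2}(w)\ge r^{2|m|}J_{f_2}(u)$. Since $J_{f_2}(u)\le\delta\|u\|_{L^1}$,
$$\limsup_{\varepsilon\downarrow0}D_\delta(\varepsilon)/\varepsilon\le2|m|\,\delta\,\|u\|_{L^1}.\tag{12}$$

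*Lower bound.* By Fubini's theorem,
$$D_\delta(\varepsilon)=\int_{-\infty}^0\int_\delta^\infty\Big(|W_{t,c}\cap\{\Phi_r\le t\}|-|W_{t,c}\cap\{u\le t\}|\Big)\,dc\,dt .$$
The integrand is nonnegative, by (H) and Proposition 4(i).

By Proposition 4(ii), there is a compact interval $T\subset(-\infty,0)$ in which (6) holds on a set of positive measure. The sets $\{\Phi_r\le t\}$, for $t\in T$ and $0\le r\le1$, lie in one compact set $Q\subset\Omega$. Put $c_0=\min_{Q\times T}f>0$. Then $W_{t,c}\supset Q$ for $t\in T$ and $c<c_0$. So for $\delta<c_0/2$,
$$D_\delta(\varepsilon)\ge\frac{c_0}2\int_T\big(|\{\Phi_r\le t\}|-|\{u\le t\}|\big)\,dt .$$
Fatou's lemma gives $\liminf_{\varepsilon\downarrow0} D_\delta(\varepsilon)/\varepsilon\ge\kappa$, for some $\kappa>0$ independent of $\delta$. For small $\delta$ this contradicts (12). $\square$

*Proof of the Corollary.* For part 1, apply Theorem A with $m=(1,0,\dots,0)$ in every unitary coordinate system. These rotations generate $U(n)$.

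For part 2, the group is a compact connected Lie group, so the union of its circle subgroups is dense. Diagonalize one such subgroup; the linear change of variables multiplies $f$ by a positive constant. Add a large multiple of $(1,\dots,1)$ to its weights, to obtain positive weights $m$. The Minkowski functional of $\Omega$ is psh and invariant under the resulting circle, so $\Omega$ is $m$-balanced. Now apply Theorem A with the weights $m$ and with $(1,\dots,1)$. $\square$

## 7. The mean field equation

In this section all $m_j$ are positive. Thus $0\in\Omega$, and the circular mean of a holomorphic function $h$ is the constant $h(0)$. Dots denote derivatives in $s$.

**Lemma 6.** *Let $\varphi(s,z)$ be bounded and continuous on $(0,1)\times\Omega$, invariant in $z$, and uniformly Lipschitz in $s$. Suppose $\varphi(\sigma+\bar\sigma,z)$ is psh in $(\sigma,z)$. Then*
$$L(s)=-\log\int_\Omega e^{-\varphi(s,\cdot)}dV$$
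*is convex. If $L$ is affine, then $\varphi(s,z)-L(s)$ is independent of $s$.*

The convexity is due to Berndtsson (see [BB1]). We need its equality case.

*Proof.* *Step 1: convexity with a remainder.* Exhaust $\Omega$ by regular sublevel sets $\Omega^j$ of a smooth invariant strictly psh exhaustion. They are strongly pseudoconvex and $m$-balanced. Convolution with radial kernels gives smooth invariant functions $\varphi_j$ with the same psh property, defined near $[1/j,1-1/j]\times\overline{\Omega^j}$. We have $\varphi_j\to\varphi$ locally uniformly and $\dot\varphi_j\to\dot\varphi$ almost everywhere, both boundedly.

Put $L_j=-\log\int_{\Omega^j}e^{-\varphi_j}dV$ and $g_j=\dot\varphi_j-L_j'$. Fix $s$, and take norms in $L^2(\Omega^j,e^{-\varphi_j}dV)$. Differentiation gives
$$e^{-L_j}L_j''=\int_{\Omega^j}\ddot\varphi_je^{-\varphi_j}dV-\|g_j\|^2 .\tag{13}$$

The function $g_j$ is invariant and has mean zero, so it is orthogonal to all holomorphic functions. By Hörmander's theorem [Hö], $g_j=\bar\partial^*\alpha^j$ for a $\bar\partial$-closed form $\alpha^j=\sum\alpha^j_k\,d\bar z_k$ with $\|\alpha^j\|\le C\|g_j\|$. Here $C$ depends only on the diameter of $\Omega$. In particular, for all $\psi\in C^\infty(\overline{\Omega^j})$,
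$$\int_{\Omega^j}\sum_k\alpha^j_k\,\partial_k\psi\;e^{-\varphi_j}dV=\int_{\Omega^j}g_j\psi\,e^{-\varphi_j}dV .\tag{14}$$

Let $H_j=\sum_{k,l}(\varphi_j)_{k\bar l}\,\alpha^j_k\overline{\alpha^j_l}$. The Morrey–Kohn–Hörmander inequality [Hö] states that
$$\sum_{k,l}\|\partial_{\bar l}\alpha^j_k\|^2+\int_{\Omega^j} H_je^{-\varphi_j}dV\le\|g_j\|^2 .$$
Plurisubharmonicity, tested on the vector $(-1,\alpha^j)$, gives
$$2\operatorname{Re}\sum_k\alpha^j_k\,\partial_k\dot\varphi_j\le\ddot\varphi_j+H_j .$$
By (14) with $\psi=g_j$, the left side has weighted integral $2\|g_j\|^2$. Combining the last two inequalities with (13), we obtain
$$\sum_{k,l}\|\partial_{\bar l}\alpha^j_k\|^2\le e^{-L_j}L_j'' .\tag{15}$$
So each $L_j$ is convex, and so is $L=\lim L_j$.

*Step 2: a holomorphic vector field.* Suppose $L$ is affine. Then $L_j'\to L'$ pointwise and $L_j''\to0$ in $L^1_{\rm loc}$. Pass to a subsequence such that, for almost every $s$, we have $L_j''(s)\to0$ and $g_j\to g:=\dot\varphi-L'$ boundedly almost everywhere in $\Omega$. Fix such an $s$.

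Extend the $\alpha^j$ by zero, and let $(X_1,\dots,X_n)$ be a weak $L^2$ limit of a subsequence. By (15), $X=\sum X_k\partial_k$ is holomorphic on $\Omega$. By (14),
$$\int_\Omega(X\psi)\,e^{-\varphi}dV=\int_\Omega g\psi\,e^{-\varphi}dV\qquad\text{for all }\psi\in C^\infty(\mathbb C^n).\tag{16}$$
Averaging $X$ over the circle action preserves (16). So we may assume $X_k(e^{i\theta}\cdot z)=e^{im_k\theta}X_k(z)$. Since all weights are positive, the Taylor series at $0$ shows that each $X_k$ is a polynomial.

*Step 3: the field vanishes.* Put $P=1_\Omega\, e^{-\varphi(s,\cdot)}$. By (16),
$$XP=-\Big(g+\sum_k\partial_kX_k\Big)P\in L^\infty$$
in the sense of distributions on all of $\mathbb C^n$. As $P$ is real, $YP\in L^\infty$ for $Y=\operatorname{Re}X$ and $Y=\operatorname{Im}X$.

In a flow box for $Y$, it follows that $P$ has a representative that is Lipschitz along almost every flow line. But $P$ takes values in $\{0\}\cup[c,\infty)$ for some $c>0$. So $1_\Omega$ is essentially constant along almost every flow line, and its support $\overline\Omega$ is preserved by the flow.

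The commuting flows of $\operatorname{Re}X$ and $\operatorname{Im}X$ are therefore complete on the compact set $\overline\Omega$. For $z\in\Omega$, the curve $\zeta\mapsto\exp(\zeta X)z$ is entire and bounded, hence constant. Thus $X=0$, and (16) gives $g=0$. We conclude that $\dot\varphi=L'$ almost everywhere. $\square$

### Proof of Theorem B

*Uniqueness.* Let $u_0,u_1$ solve (2) with the same $\Lambda$. By Theorem A, both are invariant. On $\{1<|\tau|<e\}\times\Omega$, let $U$ be the envelope of the data $u_0$ on $|\tau|=1$, $u_1$ on $|\tau|=e$, and $0$ for $z\in\partial\Omega$. With $s=\log|\tau|$ and $C=\|u_0-u_1\|_\infty$,
$$\max\{u_0-Cs,\ u_1-C(1-s),\ u_0+u_1\}\le U\le(1-s)u_0+su_1 .$$
So $U$ is continuous and psh. It has the form $U(\tau,z)=u_s(z)$, where $u_s$ is invariant in $z$, and is convex and $C$-Lipschitz in $s$.

Apply Lemma 1 to $u_0$ and $u_1$, with $\rho=u_0$ and common constants $M,\eta'$. The corresponding envelope $u'_s$ is continuous for the same reason, and
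$$M\rho\le u_s'\le(1-s)u_0'+su_1' .$$
Lemma 2 therefore applies, and $E(u'_s)$ is affine in $s$. Using (4) and letting $\eta\to0$, we get
$$(1-s)E(u_0)+sE(u_1)\le E(u_i)+\int(u_s-u_i)(dd^cu_i)^n,\qquad i=0,1 .$$

Put $L(s)=-\log\int_\Omega e^{-u_s}dV$. Differentiate these inequalities at $s=0$ and $s=1$ respectively, and use (2). This gives
$$\Lambda L'(0+)\ge E(u_1)-E(u_0)\ge\Lambda L'(1-).$$
Since $L$ is convex, it must be affine. By Lemma 6, $u_1-u_0$ is constant. The boundary values give $u_1=u_0$.

*The range of $\Lambda$.* On a bounded hyperconvex domain, (2) has a solution for every $\Lambda<(n+1)^n$ [BB1, Theorem 7.2]. Conversely, let $\Omega$ be balanced, let $u$ solve (2), and put $\mu=(dd^cu)^n$.

By Theorem A, $s\mapsto u(e^{s/2}z)$ is convex and nondecreasing as long as $e^{s/2}z\in\Omega$. Its right derivative $p(z)$ at $s=0$ is upper semicontinuous in $z$. For $a>0$, Kiselman's minimum principle [K] shows that
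$$v(z)=\inf\{u(e^{-s/2}z)+as:\ s>0,\ e^{-s/2}z\in\Omega\}$$
is psh on $\mathbb C^n$. It satisfies $\min u\le v\le a\log^+|z|^2+C$, so its total Monge–Ampère mass is at most $a^n$. By convexity, $v=u$ on the open set $\{p<a\}$. Hence $\mu\{p<a\}\le a^n$, and
$$\int p\,d\mu\ge\int_0^{\Lambda^{1/n}}(\Lambda-a^n)\,da=\frac n{n+1}\Lambda^{1+1/n}.$$

On the other hand, with $u$ extended by zero, scaling gives for $s>0$
$$\int\big(e^{-u(z)}-e^{-u(e^{s/2}z)}\big)dV=(1-e^{-ns})\int(e^{-u}-1)\,dV .$$
The integrand on the left is nonnegative. Dividing by $s$ and using Fatou's lemma, we get $\int_\Omega pe^{-u}dV\le n\int_\Omega(e^{-u}-1)\,dV$. So $\int p\,d\mu<n\Lambda$. The two bounds give $\Lambda<(n+1)^n$. $\square$

## 8. Proof of Theorem C

We may assume $u\not\equiv0$. Take $\Omega=B$ and $m=(1,\dots,1)$. By Propositions 3 and 4(i), $\Phi_0$ is an invariant continuous psh function with zero boundary values, and
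$$I(\Phi_0)\le I(u),\qquad|\{\Phi_0\le t\}|\ge|\{u\le t\}| .$$
For such functions, the Schwarz symmetrization (the radial nondecreasing equimeasurable rearrangement) is psh and does not increase $I$ [BB2, Theorems 2.3 and 2.4]. Take $u^\sharp$ to be the Schwarz symmetrization of $\Phi_0$.

To prove (3), we may replace $K$ by its closed $\delta$-neighbourhoods, since capacity is continuous along decreasing sequences of compact sets. The relative extremal function $u$ of $K$ then lies in $\mathcal P$, equals $-1$ on $K$, and has $I(u)=\operatorname{Cap}(K)$.

Write $u^\sharp=\chi(\log|z|^2)$ and $|K|=e^{-na}$. Then $\chi(-a)\le-1$, $\chi(0)=0$, and $I(u^\sharp)=\int_{-\infty}^0\chi'(s)^{n+1}ds$. By Hölder's inequality,
$$1\le\int_{-a}^0\chi'(s)\,ds\le a^{n/(n+1)}\operatorname{Cap}(K)^{1/(n+1)} .$$
This is (3). For $K=\{\log|z|^2\le-a\}$ we have $\operatorname{Cap}(K)=a^{-n}$, so equality holds. $\square$

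## References

[BZ] P. Badiane, A. Zeriahi, *The eigenvalue problem for the complex Monge–Ampère operator*, J. Geom. Anal. 33 (2023).

[BT] E. Bedford, B. A. Taylor, *The Dirichlet problem for a complex Monge–Ampère equation*, Invent. Math. 37 (1976); *A new capacity for plurisubharmonic functions*, Acta Math. 149 (1982).

[BB1] R. Berman, B. Berndtsson, *Moser–Trudinger type inequalities for complex Monge–Ampère operators and Aubin's "hypothèse fondamentale"*, Ann. Fac. Sci. Toulouse Math. (2022); arXiv:1109.1263.

[BB2] R. Berman, B. Berndtsson, *Symmetrization of plurisubharmonic and convex functions*, Indiana Univ. Math. J. 63 (2014).

[B1] B. Berndtsson, *Curvature of vector bundles associated to holomorphic fibrations*, Ann. of Math. 169 (2009).

[B2] B. Berndtsson, *A Brunn–Minkowski type inequality for Fano manifolds and some uniqueness theorems in Kähler geometry*, Invent. Math. 200 (2015).

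[BL] B. Berndtsson, L. Lempert, *A proof of the Ohsawa–Takegoshi theorem with sharp estimates*, J. Math. Soc. Japan 68 (2016).

[Bl] Z. Błocki, *Estimates for the complex Monge–Ampère operator*, Bull. Polish Acad. Sci. Math. 41 (1993).

[Br] F. Brock, *Continuous rearrangement and symmetry of solutions of elliptic problems*, Proc. Indian Acad. Sci. Math. Sci. 110 (2000).

[Ce] U. Cegrell, *Pluricomplex energy*, Acta Math. 180 (1998); *The general definition of the complex Monge–Ampère operator*, Ann. Inst. Fourier 54 (2004).

[CM] H. Chen, L. Ma, *Radial symmetry for the positive Kähler–Einstein Dirichlet problem on the ball*, arXiv:2611.21007.

[DWWZ] J. Deng, J. Wang, X.-J. Wang, B. Zhou, *Moser–Trudinger inequalities and the complex Monge–Ampère mean field equation*, arXiv:2611.22876.

[GNN] B. Gidas, W.-M. Ni, L. Nirenberg, *Symmetry and related properties via the maximum principle*, Comm. Math. Phys. 68 (1979).

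[GKY] V. Guedj, B. Kolev, N. Yeganefar, *Kähler–Einstein fillings*, J. London Math. Soc. 88 (2013).

[HLX] W. He, L. Li, X. Xu, *On the residual Monge–Ampère mass of plurisubharmonic functions, III: uniformly directional Lipschitz*, arXiv preprint, October 2024.

[Hö] L. Hörmander, *$L^2$ estimates and existence theorems for the $\bar\partial$ operator*, Acta Math. 113 (1965).

[K] C. O. Kiselman, *The partial Legendre transformation for plurisubharmonic functions*, Invent. Math. 49 (1978).

[Li] C. Li, *A Pohožaev identity and critical exponents of some complex Hessian equations*, arXiv:1309.5623.

[Lio] P.-L. Lions, *Two geometrical properties of solutions of semilinear problems*, Applicable Anal. 12 (1981).

[LP] C. H. Lu, T.-T. Phung, *On uniqueness of solutions to complex Monge–Ampère mean field equations* (2025).

[W] J. B. Walsh, *Continuity of envelopes of plurisubharmonic functions*, J. Math. Mech. 18 (1968).
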